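\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{remm}{Remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\En}{\mathcal E}

\begin{document}
\title{\Large On the Smart Kinetic Walk in Three and More Dimensions:\\
\large The Size Exponent for Trivalent Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\footnotesize {\bf Abstract: }}The smart kinetic walk, or indefinitely growing self--avoiding walk, is shown to have size exponent $\nu=1/2$ on every periodic trivalent lattice of dimension $d\ge3$. The proof rests on an energy bound for the walk which holds in arbitrary slit domains.
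\end{quote}

\section{Introduction}

The purpose of this note is to determine how far the smart kinetic walk travels in $n$ steps when the dimension is at least three. Call an infinite self--avoiding path a \emph{ray}, and call a finite path \emph{extendable} if it is the beginning of a ray. The \emph{smart kinetic walk} $\gamma$ starts at a vertex $o$ and chooses each step uniformly among those which keep it extendable. Equivalently, it is the infinite branch of a randomized depth--first search. It was introduced in \cite{WT} and \cite{KL}, and it is the case $b=0$ of the Laplacian--$b$ walk, see \cite{Lawler}.

On the hexagonal lattice the walk is the exploration process of critical percolation, so Cardy's formula and SLE$_6$ are available and give $\nu=4/7$; see \cite{Smirnov}, \cite{SW}, \cite{CN}. The walk is also a standard model for a polymer at the $\theta$--point \cite{CJMS}, whose upper critical dimension is believed to be three \cite{dG}. One therefore expects $\nu=1/2$ for $d\ge3$. Diffusive behavior is known for the uniform self--avoiding walk when $d\ge5$ \cite{HS}, and for certain self--repelling walks which may revisit sites when $d\ge3$ \cite{HTV}. For the smart kinetic walk we know of no earlier determination of $\nu$ in three dimensions.

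We work on a \emph{trivalent lattice} $\Gamma$. This means a connected simple graph with degrees at most three, whose vertices form a locally finite subset of $\mathbb R^d$, and which is invariant under translations by $\Z^d$. The Laves graph and the hyperhoneycomb lattice are examples with $d=3$. The main result, Theorem \ref{main}, says that for every such $\Gamma$ with $d\ge3$, almost surely
\[
\max_{k\le n}|\gamma_k-o|=n^{1/2+o(1)}.
\]
There is no small parameter, and no symmetry beyond periodicity is assumed.

Here is the method. As in \cite{KS}, we view $\gamma$ as the path issuing from a defect in a uniform even subgraph (\S2). For planar graphs, an exact orthogonality relation for this ensemble was found in \cite[Proposition 2.2]{OpenAI}, and in \cite[\S2]{Li} it was tested against electrical flows to bound crossing probabilities. In \S3 we adapt both arguments to non--planar graphs with boundary; the orientation of each loop replaces the orientation of the plane. The resulting energy bound gives $\nu\ge1/2$. Its constant is the same for all graphs, so it also applies in the domain slit by any past of the walk. In \S4 we use it in this way to build \emph{switches}: local patterns at which a path is reconnected at random to another path, which with high probability is a different one. In \S5 the net progress of a path is written in terms of a forward and a backward martingale, both driven by the switches. This gives $\nu\le1/2$. The use of frequent local patterns goes back to \cite{Kesten}, and forward and backward martingales to \cite{LZ} (see also \cite{NPSS}).

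\begin{remm}
We determine the exponent only. Convergence to Brownian motion is not proved here. The bound on the degrees is essential for \S2, so the walk on $\Z^3$ itself is not covered.
\end{remm}

Paths are self--avoiding unless otherwise stated. The letter $C$ denotes constants which depend only on $\Gamma$. The only outside input concerns $\Z^d$, $d\ge3$: a finitely supported $\mu\ge0$ is the divergence of a flow with energy at most
\begin{equation}\label{green}
C\sum_{y,y'}\mu(y)\mu(y')(1+|y-y'|)^{2-d}.
\end{equation}
This is the usual Green function estimate; see \cite[Chapter 4]{LL} and \cite[Chapter 2]{LP}.

\section{Even Subgraphs}

Let $G$ be a countable graph with degrees at most three. A configuration $\omega$ is a set of edges, which are called \emph{occupied}. For a finite vertex set $S$, let $\Omega_S$ be the set of configurations whose vertices of odd degree are exactly those of $S$. Under symmetric difference $\Omega_\emptyset$ is a compact group, and each nonempty $\Omega_S$ is a coset of it. We write $\PP_S$ for the corresponding Haar probability measure (cf.\ \cite{ARS}). In a configuration of $\Omega_\emptyset$, the nontrivial components are cycles and bi--infinite paths. We call them \emph{strands}.

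For a finite edge set $F$, let $N(F)$ be the number of distinct restrictions to $F$ of elements of $\Omega_\emptyset$. Restriction is a homomorphism, so for all $S$ and $\xi$
\begin{equation}\label{cyl}
\PP_S(\omega\cap F=\xi)\in\{0,\ 1/N(F)\}.
\end{equation}
Given $\omega\cap F$, the remaining edges have law $\PP_{S'}$ in the graph with $F$ deleted, for the appropriate $S'$. In particular, the states of finitely many further edges are uniform among the possible ones.

For a path $\eta=(\eta_0,\dots,\eta_n)$, let $F(\eta)$ be the set of edges meeting $\{\eta_0,\dots,\eta_{n-1}\}$. Let $E(\eta)$ be the event that the occupied edges in $F(\eta)$ are exactly those of $\eta$.

\begin{lemma}\label{law}
Let $\gamma$ be the smart kinetic walk from $o$ in $G$, and let $\eta$ be an extendable path from $o$. Then $\PP(\gamma\text{ begins with }\eta)\le 8/N(F(\eta))$. If $o$ has degree at most two, this probability equals $1/N(F(\eta))$, and $\gamma$ has the law of the component of $o$ under $\PP_{\{o\}}$.
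\end{lemma}

\begin{proof}
A ray extending $\eta$ belongs to $\Omega_{\{o\}}\cap E(\eta)$, so $\PP_{\{o\}}(E(\eta))=1/N(F(\eta))$. Suppose $n\ge1$. On $E(\eta)$ the vertex $o$ has degree one and all other vertices have degree zero or two, so the component of $o$ is a ray. Hence $E(\eta)$ is the disjoint union of the events $E(\eta x)$ over the extendable one--step continuations $\eta x$. The set $F(\eta x)$ does not depend on $x$, so there are $N(F(\eta x))/N(F(\eta))$ such continuations. The transition probabilities of $\gamma$ therefore telescope, and the first claim follows from $N(F(\eta_0\eta_1))\le8$. If $o$ has degree at most two, the argument applies to $n=0$ as well.
\end{proof}

The \emph{hull} $\widehat A$ of a vertex set $A$ is the set of vertices from which every ray meets $A$. Hulls control the connections between defects:

\begin{lemma}\label{connect}
Suppose that all vertices of $S$ have degree at most two in $G$. Let $v\ne w$ be vertices of $S$ in the same infinite component of $G$, and let $\gamma$ be the smart kinetic walk from $v$. Then
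\[
\PP_S(v\text{ and }w\text{ are joined in }\omega)\le\PP(w\in\widehat\gamma).
\]
\end{lemma}

\begin{proof}
If $v$ and $w$ are joined, their component is a path $\pi$ from $v$ to $w$. Let $\eta=(\pi_0,\dots,\pi_k)$ be its shortest initial segment whose hull contains $w$. There is a ray from $w$ which avoids $\pi_0,\dots,\pi_{k-1}$, and the rest of $\pi$ also avoids these vertices. So $\eta$ is extendable. No path $\eta$ obtained in this way is a proper initial segment of another. By \eqref{cyl} and Lemma \ref{law}, $\PP_S(E(\eta))\le\PP(\gamma\text{ begins with }\eta)$. Summing over $\eta$ completes the proof.
\end{proof}

\section{An Energy Bound for General Graphs}

We start in finite volume. Let $V$ be a finite set of vertices of $G$. Keep only the edges meeting $V$, and identify all their endpoints outside $V$ to one point $\partial$. Let $\omega$ be uniform among the configurations which are even at every vertex of $V$. It consists of \emph{cycles}, which lie in $V$, and \emph{arcs}, which run from $\partial$ to $\partial$ through $V$.

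Let $L$ be a cycle or an arc, with either orientation. At a vertex $t\in L\cap V$ of degree three in $G$ there is an incoming edge $e^-$, an outgoing edge $e^+$ and a \emph{spare} edge $e^0$. Two such vertices are in the same \emph{class} if they are joined by a path which begins and ends with their spare edges and has no inner vertex in $L\cap V$. This path may pass through $\partial$. If $L$ is a cycle of $\omega$, we define \emph{strict classes} by requiring in addition that the path avoid $\partial$ and all arcs of $\omega$.

At each $t\in V$ of degree three, fix real numbers $a_t(e)$ on the three incident edges, with sum zero. Put
\[
X_t(L)=a_t(e^0),\qquad Y_t(L)=a_t(e^+)-a_t(e^-).
\]

\begin{lemma}[Orthogonality]\label{orth}
In this setting
\[
\EE\sum_{\text{\rm arcs }L}\ \sum_{\text{\rm classes }c}\Big(\sum_{t\in c}X_t(L)\Big)^2\le\frac43\sum_{t,e}a_t(e)^2.
\]
\end{lemma}

\begin{proof}
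Call the left side $Q_1$. Define $Q_2,Q_3,Q_4\ge0$ by the same expression, with these changes:
\begin{itemize}
\item $Q_2$ uses $Y$, arcs and classes;
\item $Q_3$ uses $Y$, cycles and classes;
\item $Q_4$ uses $X$, cycles and strict classes.
\end{itemize}
Expand the squares in $Q=9Q_1+Q_2+4Q_3+12Q_4$. The diagonal terms add up to at most $12\sum a_t(e)^2$. It is therefore enough to show that the terms belonging to each pair $t\ne u$ cancel.

1. Let $\omega'$ be uniform among the configurations whose odd vertices in $V$ are $t$ and $u$. (If there are none, the pair contributes nothing.) The two ensembles have the same cardinality. Fix a possible cycle or arc $L$ through $t$ and $u$. If $t$ and $u$ are in the same class, then symmetric difference with a fixed connecting path is a bijection from $\{\omega\supset L\}$ to $\{\omega'\supset L\}$. Conversely, if $\omega'\supset L$, then $\omega'\setminus L$ contains such a connecting path. So the $(t,u)$ term of $Q_1$ equals
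\[
\EE\sum_L X_t(L)X_u(L),
\]
where the sum is over all arcs $L\subset\omega'$ through $t$ and $u$. The same holds for $Q_2$ and $Q_3$.

For $Q_4$, fix both the cycle $L$ and the union of the arcs, and use a connecting path which avoids this union and $\partial$. The bijection leaves the components reaching $\partial$ unchanged. We obtain the sum over those cycles $L\subset\omega'$ for which $\omega'\setminus L$ joins $t$ to $u$ without using $\partial$.

2. Now fix $\omega'$. It contributes only if $t$ and $u$ have degree three in $\omega'$. Follow the three paths from each of them until they reach $t$, $u$ or $\partial$. A cycle or arc through both vertices exists only in the three cases below. We write $a_0,a_1,a_2$ and $b_0,b_1,b_2$ for the weights at $t$ and $u$, with equal indices on a path joining them.

\emph{All three paths join $t$ to $u$.} There are three cycles and no arc. Their contribution to $Q_4$ is $\sum_ia_ib_i$. Their contribution to $Q_3$ is $-\sum_{i<j}(a_i-a_j)(b_i-b_j)=-3\sum_ia_ib_i$. These cancel in $Q$.

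\emph{Paths $1$ and $2$ join $t$ to $u$, and the others go to $\partial$.} Put $A=a_0b_0$ and $B=(a_1-a_2)(b_1-b_2)$. The one cycle contributes $-B$ to $Q_3$ and nothing to $Q_4$. The two arcs contribute to $Q_1$ and $Q_2$, respectively,
\[
a_1b_1+a_2b_2=\tfrac12(A+B),\qquad \sum_{j=1,2}(a_j-a_0)(b_0-b_j)=-\tfrac12(9A+B).
\]
The total in $Q$ is $\frac92(A+B)-\frac12(9A+B)-4B=0$.

\emph{Path $0$ joins $t$ to $u$, and the others go to $\partial$.} There are four arcs and no cycle. Their contribution to $Q_1$ is $(a_1+a_2)(b_1+b_2)=a_0b_0$. Their contribution to $Q_2$ is $\sum_{i,j=1,2}(a_0-a_i)(b_j-b_0)=-9a_0b_0$. These cancel too.
\end{proof}

A \emph{flow} is an antisymmetric function $\theta$ on oriented edges. Its \emph{energy} is $\sum\theta(e)^2$, summed over unoriented edges. For a finitely supported $\mu\ge0$, let $\En_G(\mu)$ be the infimum of the energies of flows in $G$ with divergence $\mu$.

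\begin{prop}\label{energy}
Let $G$ be infinite and connected, with degrees at most three. Then
\[
\EE_\emptyset\sum_{\text{\rm infinite strands }L}\mu(\widehat L)^2\le21\,\En_G(\mu).
\]
\end{prop}

\begin{proof}
Let $\theta$ have divergence $\mu$ and energy $\En$. Take a finite set $V$ such that all components of $G\setminus V$ are infinite. Any configuration on the edges meeting $V$ which is even on $V$ extends to an element of $\Omega_\emptyset$: add, modulo two, a ray in $G\setminus V$ from each odd vertex. So $\PP_\emptyset$ induces the finite ensemble of Lemma \ref{orth}.

Write $\theta_t(e)$ for the flow out of $t$ along $e$, and take $a_t(e)=\theta_t(e)-\mu(t)/3$. Then $\sum a_t(e)^2\le2\En$. For an arc $L$, let $H_L\supset L\cap V$ be the set of vertices of $V$ from which every path to $\partial$ meets $L\cap V$. Let $c$ be the (possibly empty) class of vertices whose spare edges lead to $\partial$ without returning to $L\cap V$. The edges leaving $H_L$ are the spare edges of $c$ and the two end edges $e_1,e_2$ of $L$. Orienting the latter toward $\partial$, we get
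\[
\sum_{t\in c}X_t(L)+\theta(e_1)+\theta(e_2)=\mu(H_L)-\tfrac13\mu(c)\ge\tfrac23\mu(H_L).
\]
Square this, sum over the arcs and apply Lemma \ref{orth}:
\[
\tfrac49\,\EE\sum_L\mu(H_L)^2\le2\cdot\tfrac83\En+4\En=\tfrac49\cdot21\,\En.
\]

Now let $V$ increase to the whole vertex set. If $L$ is an infinite strand, each point of $\widehat L$ lies on $L$ or in a finite component of $G\setminus L$. So for large $V$ there is a single arc $L'\subset L$ with $\widehat L\cap\operatorname{supp}\mu\subset H_{L'}$. Different strands give different arcs, and Fatou's lemma finishes the proof.
\end{proof}

\begin{cor}\label{onesided}
If moreover $o$ has degree at most two in $G$, the smart kinetic walk from $o$ satisfies $\EE\,\mu(\widehat\gamma)^2\le42\,\En_G(\mu)$.
\end{cor}

\begin{proof}
Attach a new ray to $o$, and apply Proposition \ref{energy} to the enlarged graph. The new ray is occupied with probability $1/2$. Given this, the configuration on $G$ has law $\PP_{\{o\}}$. By Lemma \ref{law} the strand through $o$ is then the new ray followed by $\gamma$, and its hull contains $\widehat\gamma$.
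\end{proof}

\section{Switches}

From now on $\Gamma$ is a trivalent lattice with $d\ge3$, and $\omega$ has law $\PP_\emptyset$ on $\Gamma$. We first set up coordinates in which $\Gamma$ looks like $\Z^d$. The unit vectors are $\mathbf e_1,\dots,\mathbf e_d$.

\begin{lemma}\label{blocks}
There are an integer $\ell$ and a finite connected vertex set $\beta$ with the following properties. The \emph{blocks} $\beta_y=\beta+\ell y$, $y\in\Z^d$, partition the vertices of $\Gamma$, and $\beta_y$ is adjacent to $\beta_{y+\mathbf e_j}$ for every $j$.
\end{lemma}

\begin{proof}
Fix a vertex $v$ and, for each $j$, a path from $v$ to $v+\mathbf e_j$. Let $\beta'$ be the component of $v$ in the subgraph induced on $v+[-\ell/2,\ell/2)^d$. Translates of the fixed paths show that $v+s\mathbf e_j\in\beta'$ for all integers $|s|\le\ell/2-C$. They also give a path from $\beta'$ to $\beta'+\ell\mathbf e_j$ within distance $C$ of $v+\ell\mathbf e_j/2$, with inner vertices in neither set. Add these inner vertices to $\beta'$, for each $j$. For large $\ell$ we obtain a connected set whose translates by $\ell\Z^d$ are disjoint and have the required adjacencies. As long as the translates do not cover $\Gamma$, some uncovered vertex is adjacent to the set, and we add it. This stops after finitely many steps.
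\end{proof}

Write $y(x)=y$ for $x\in\beta_y$, and put $\Lambda_r=\{x:\|y(x)\|_\infty\le r\}$. In this section and the next, the distance between $x$ and $x'$ is $\|y(x)-y(x')\|_\infty$. Let $\kappa$ be the largest distance between adjacent vertices. The \emph{height} of $x$ is $y_1(x)$.

Fix, periodically, one edge between each pair of neighboring blocks, and call it a \emph{link}. Disjoint paths of $\Z^d$ then lift to disjoint paths of $\Gamma$ through the corresponding blocks. Flows lift as well, by routing along a spanning tree inside each block. Their nonnegative sources may be distributed within each block as we like, and the energy grows by at most a factor $C$. We record two consequences of \eqref{green}.
\begin{itemize}
\item[(F1)] The counting measure on $\Lambda_r$ has $\En_\Gamma\le Cr^{d+2}$ for $r\ge1$.
\item[(F2)] Take $m$ vertices in distinct blocks of a quadrant $\{y_1\ge s,\ y_3\ge s'\}$. The uniform probability measure on them is the divergence of a flow inside that quadrant with energy at most $Cm^{-1/3}$.
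\end{itemize}
For (F2), note that \eqref{green} is at most $Cm^{2/d-1}$. Folding the flow into the quadrant by two reflections multiplies its energy by at most four.

We now describe a construction above a block $\beta_{y_0}$. It depends on an integer $m$. We use the relative coordinates $z=y-y_0$, and unlisted coordinates are zero.

\begin{defn}[Chambers and Stalks]\label{chamber}
For $s=0,1,2$, let $B_s$ be the union of the blocks $(i,0,0)$ with $s\kappa\le i<(s+1)\kappa$. Put $z_*=(3\kappa+1,0,0)$. The \emph{chamber} $W$ consists of $B_2$, the cube of blocks $z_*+\{-1,0,1\}^3$, and three \emph{arms}
\[
\{z_*+i\mathbf f:2\le i\le m+1\},\qquad \mathbf f=\mathbf e_1,\ \mathbf e_2,\ -\mathbf e_2.
\]
An \emph{exit} is a link from a block of an arm in the direction $\mathbf e_3$. Let $O$ be the union of the blocks with $z_1\ge0$ outside $B_0\cup B_1\cup W$. Every vertex of $O$ starts a ray in $O$, obtained by moving in one of the directions $\pm\mathbf e_3$.

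A \emph{bridge} is a path from $B_0$ to $B_2$ whose set $J$ of inner vertices lies in $B_1$. By the choice of $\kappa$, $J$ is nonempty. The \emph{pockets} of the bridge are the components of $B_1\setminus J$ with no neighbor in $O$. We fix a bridge for which $J$ and the pockets together have as few vertices as possible. Its last edge is the \emph{entrance}. For each $x\in\beta_{y_0}$ we fix a path in $B_0$ from $x$ to the start of the bridge. This path followed by the bridge is the \emph{stalk} of $x$. All choices are the same, up to translation, for all $y_0$.
\end{defn}

The choice of bridge guarantees that
\begin{equation}\label{pocket}
\text{a pocket adjacent to $W$ has all its outside neighbors in $J\cup W$.}
\end{equation}
Indeed, the outside neighbors of $B_1$ lie in $B_0\cup B_2\cup O$. So a pocket violating \eqref{pocket} is adjacent to both $B_0$ and $B_2$, and it contains the inner vertices of a second bridge. Every vertex of $B_1\setminus J$ outside the old pockets is still connected to $O$ off the second bridge. So is at least one vertex of $J$, because $B_1$ is connected and adjacent to $O$. This contradicts minimality.

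\begin{defn}[Switches]\label{switch}
Choose one exit in each arm. These three edges and the entrance are the four \emph{ports}. Each of the three pairings of the ports can be realized by two disjoint paths through $W$. To see this, it suffices to pair the points $\pm\mathbf e_1,\pm\mathbf e_2$ in $\{-1,0,1\}^3$. Two of the pairings use corners of the square $z_3=0$. In the third, one path goes through $0$ and the other through $\mathbf e_3$.

Fix one realization for each choice of exits and pairing. Declare its edges, ports included, occupied, and all other edges meeting $W$ vacant. This gives $3m^3$ patterns. We say that $W$ \emph{carries a switch} if $\omega$ shows one of them, and we call the pairing its \emph{setting}. The switch is \emph{bad} if its two paths belong to the same strand of $\omega$.
\end{defn}

Changing the setting adds to $\omega$ a finite even subgraph inside $W$. Such an addition preserves $\PP_\emptyset$.

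\begin{lemma}[Switches at Record Heights]\label{record}
Let $x\in\beta_{y_0}$ have height at least $j$.

\emph{(I)} Let $F$ consist of all edges meeting the stalk of $x$ at a vertex outside $W$, together with finitely many edges which have an endpoint of height less than $j$. Let $\mathcal C$ be an event of positive probability which prescribes $\omega\cap F$ and on which the stalk is occupied. Then $\PP(W\text{ carries a switch}\mid\mathcal C)=p$, where $p>0$ depends only on $\Gamma$ and $m$.

\emph{(II)} Let $\sigma$ be a path made of one or more vertices of height less than $j$, followed by the stalk of $x$, with $\PP(\sigma\subset\omega)>0$. Then
\[
\PP(W\text{ carries a bad switch}\mid\sigma\subset\omega)\le Cm^{-1/6}p.
\]
\end{lemma}

\begin{proof}
(I) We claim that a configuration $\xi$ on the edges meeting $W$ is compatible with $\mathcal C$ if and only if:
\begin{itemize}
\item[(a)] it is even at each vertex of $W$;
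\item[(b)] the entrance is its only occupied edge between $J$ and $W$;
\item[(c)] it has an even number of occupied edges between $W$ and each pocket.
\end{itemize}
On $\mathcal C$ the only occupied edges meeting $J$ are those of the bridge. With \eqref{pocket}, this shows that the conditions are necessary. Conversely, take any $\omega\in\mathcal C$ and overwrite it with $\xi$. The vertices which become odd lie in $O$ or in $B_1\setminus J$. By (c), each pocket contains an even number of them, and we pair these by paths in the pocket. From each of the others we take a ray in $O\cup(B_1\setminus J)$. Adding these paths and rays modulo two gives an even configuration. It changes no edge of $F$ and no edge meeting $W$. This proves the claim.

Conditions (a)--(c) do not depend on $x$ or $\mathcal C$, and all $3m^3$ patterns satisfy them. By \eqref{cyl} the compatible configurations are equally likely, and (I) follows.

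(II) The event $\sigma\subset\omega$ prescribes exactly the edges meeting the inner vertices of $\sigma$, so the proof of (I) applies. In particular, given that there is a switch, its three exits are independent and uniform. Let $G$ be $\Gamma$ with $W$ and the inner vertices of $\sigma$ removed. This graph does not depend on the pattern. Given the pattern, $\omega$ has law $\PP_S$ on $G$ with $S=\{w_0,w_1,w_2,w_3\}$. Here $w_0$ is the first vertex of $\sigma$, and $w_1,w_2,w_3$ are the outer endpoints of the exits. These vertices have degree at most two in $G$. If the switch is bad, two of them are joined by an occupied path in $G$.

Fix $0\le i<k\le3$ and the position of $w_i$. Let $\mu$ be uniform on the $m$ possible positions of $w_k$. One more step in the direction $\mathbf e_3$ leads from these positions into the quadrant $\{z_1\ge0,\ z_3\ge2\}$, which lies in $G$. So they belong to one infinite component of $G$, and $\En_G(\mu)\le Cm^{-1/3}$ by (F2). We may assume that $w_i$ lies in this component. Let $\gamma$ be the smart kinetic walk from $w_i$ in it. By Lemma \ref{connect} and Corollary \ref{onesided}, the probability that $w_i$ is joined to $w_k$, averaged over $w_k$, is at most
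\[
\EE\,\mu(\widehat\gamma)\le\big(42\,\En_G(\mu)\big)^{1/2}\le Cm^{-1/6}.
\]
It remains to sum over the six pairs.
\end{proof}

\section{Counting Crossings}

Let $M(r)$ be the expected maximal number of edge--disjoint paths in $\omega$ which start in $\Lambda_r$ and end at distance at least $r$ from their starting point. For diffusive strands this should be of order $r^{d-2}$.

\begin{prop}\label{renorm}
For each integer $K\ge2$ and all integers $r\ge r_0(K)$,
\[
M(9Kr)\le CK^{d-2}M(r),
\]
where $C$ does not depend on $K$.
\end{prop}

\begin{proof}
We first fix the constants. Take $m$ so large that the factor $Cm^{-1/6}$ in Lemma \ref{record} is at most $1/(K(1+\log K))$. Put $n=\lceil(\log K)/p\rceil$, so that
\begin{equation}\label{choice}
(1-p)^n\le1/K,\qquad np\cdot Cm^{-1/6}\le1/K.
\end{equation}
Take an integer $D>\kappa$ such that $B_0\cup B_1\cup W$ and its neighbors lie at distance less than $D/2$ from $\beta_{y_0}$. We will take $r$ large in terms of all these. The argument has five parts.

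\medskip
1. \emph{Reduction to a box.} Put $R=9Kr$. Stop a path counted by $M(R)$ when it first reaches distance $R$ from its starting point. It then lies in $\Lambda_{3R}$. It also crosses a slab $\{sR/3\le\pm y_i<(s+1)R/3\}$ in the increasing direction, for some $i$, some sign and some integer $|s|\le9$. The constructions of \S4 can be made in each of the $2d$ directions, so we treat only the slab $\{0\le y_1<3Kr\}$.

Let $U$ be the part of this slab in $\Lambda_{4R}$. A \emph{crossing} is an oriented arc of $\omega$ through $U$ which comes from negative height, stays in $\Lambda_{3R}$, and leaves $U$ at height at least $3Kr$. Let $Z$ be the number of crossings. It suffices to show that $\EE Z\le CK^{d-2}M(r)$.

Divide $U$ into $K$ \emph{layers} $U\cap\{b\le y_1<b+3r\}$, where $b=0,3r,6r,\dots$. An \emph{ascent} starts with an occupied edge from height less than $b$ into the layer, and follows $\omega$ until it leaves the layer. It is \emph{tall} if it reaches height at least $b+r$. It is \emph{complete} if it stays in $\Lambda_{3R}$ and leaves at height at least $b+3r$. Two ascents of a layer are edge--disjoint unless one is the reversal of the other, and their starting points are covered by $CK^{d-1}$ translates of $\Lambda_r$. So the total number $T$ of tall ascents in all layers satisfies
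\begin{equation}\label{tall}
\EE T\le CK^dM(r).
\end{equation}

\medskip
2. \emph{Active switches.} Give the blocks i.i.d.\ uniform labels, independent of $\omega$. Call a block \emph{eligible} if it lies in $\Lambda_{3R}$ and has the largest label within distance $D$. The sets $B_0\cup B_1\cup W$ above different eligible blocks are disjoint.

The \emph{levels} of a layer are the heights $j=b+r+3Di$ with $0\le i\le r/(3D)$. Suppose that an ascent first reaches height at least $j$ at the vertex $x$. The level $j$ is \emph{prepared} for this ascent if the block of $x$ is eligible and the ascent continues along the stalk of $x$. It is a \emph{success} if, in addition, the chamber carries a switch. For large $r$ the chamber lies inside the layer.

We go through the levels in increasing order. At level $j$, follow each ascent of the layer until it ends, or enters a switch which is already active, or reaches height at least $j$. In the last case, if $j$ is a success for the ascent, declare the corresponding switch \emph{active}.

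This procedure never looks at the setting of an active switch. Before the switch becomes active, the paths which we follow stop below its chamber. Afterwards they stop on entering it. Also, the presence of a stalk and a switch above an eligible block does not depend on the setting of any active switch. So changing the settings of the active switches does not change which switches are active. Let $\mathcal G$ be the $\sigma$--field generated by the labels, the positions and ports of the active switches, and $\omega$ outside their chambers. It follows that
\begin{equation}\label{iid}
\text{given $\mathcal G$, the settings of the active switches are independent and uniform.}
\end{equation}

\medskip
3. \emph{Error terms.} Let $Z_{\rm miss}$ be the number of complete ascents which meet no active switch, and let $Z_{\rm bad}$ be the number of bad active switches. We claim that for large $r$
\begin{equation}\label{errors}
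\EE Z_{\rm miss}\le2\EE T/K,\qquad \EE Z_{\rm bad}\le2\EE T/K.
\end{equation}
Fix a directed edge and condition on the event that it starts a tall ascent. Reveal this ascent step by step. On arrival at each level, reveal the labels which decide eligibility; these have not been seen before.

Suppose the ascent arrives at a level at a vertex $x\in\Lambda_{3R}$. The path so far, followed by the stalk of $x$, extends to a bi--infinite path: continue downward from its start and upward from its end. So the stalk is a possible continuation. By \eqref{cyl}, the level is prepared with conditional probability at least some $q>0$ which does not depend on $r$. For large $r$, the probability that the ascent is complete and has fewer than $n$ prepared levels is therefore at most $1/K$.

Next, repeat the exploration, but at each prepared level reveal also the edges meeting the chamber. Those revealed at earlier levels lie below the present level, so Lemma \ref{record}(I) applies each time. Hence the probability that there are $n$ prepared levels and that the first $n$ of them all fail is at most $(1-p)^n\le1/K$. An ascent with a success meets an active switch, either at that level or earlier. Summing over the starting edge gives the first bound in \eqref{errors}.

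Every active switch comes from the first success of some ascent. We have just seen that this success comes after the $n$th prepared level with probability at most $1/K$. Return to the first exploration, in which only the path and the labels are revealed. Lemma \ref{record}(II) and \eqref{choice} show that the expected number of bad switches at the first $n$ prepared levels is at most $1/K$. Summing over the starting edge gives the second bound.

\medskip
4. \emph{Two martingales.} Let $f$ be a port of an active switch. Follow $\omega$ outward from $f$ until it enters an active switch or leaves the layer. Put $g(f)=1$ if it leaves the layer at height less than $b$, and $g(f)=0$ otherwise. The function $g$ is $\mathcal G$--measurable. For an oriented arc $L$ through $U$, put
\[
\Phi(L)=\sum\big(g(f)-g(f')\big).
\]
The sum is over the passages of $L$ through active switches, entering by $f$ and leaving by $f'$.

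Let $L$ be a crossing, and consider its maximal pieces inside one layer. Give each piece the value
\[
\mathbf 1\{\text{it comes from height}<b\}-\mathbf 1\{\text{it leaves to height}<b\}.
\]
These values add up to $1$. A piece which meets an active switch contributes exactly its value to $\Phi(L)$. A piece of positive value is a complete ascent. Summing over layers and crossings, we find
\begin{equation}\label{progress}
KZ\le\sum_{\text{crossings }L}\Phi(L)+Z_{\rm miss}.
\end{equation}

For two ports of one switch, put
\[
\xi(f,f')=g(f')-\tfrac13\sum_{f''\ne f}g(f''),
\]
where $f''$ runs over the three ports other than $f$. Then $|\xi|\le1$ and
\begin{equation}\label{fb}
g(f)-g(f')=\tfrac32\big(\xi(f',f)-\xi(f,f')\big).
\end{equation}
Let $\Xi(L)$ be the sum of $\xi(f,f')$ over the \emph{first} passages of $L$ through active switches. Condition on $\mathcal G$ and follow the arc which enters $U$ by a given occupied edge. By \eqref{iid}, at each first passage the outgoing port is uniform among the other three, whatever has happened before. Thus $\Xi(L)$ is a sum of martingale differences bounded by one. Each ascent activates at most one switch, and each switch is passed four times by oriented arcs. Therefore
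\begin{equation}\label{qv}
\EE\sum_{\text{oriented arcs }L}\Xi(L)^2\le4\EE T.
\end{equation}

\medskip
5. \emph{Conclusion.} Let $L^*$ be the reversal of $L$. By \eqref{fb}, a switch which $L$ passes once contributes equally to $\Phi(L)$ and to $\frac32(\Xi(L^*)-\Xi(L))$. A switch which $L$ passes twice is bad, and its two contributions differ by at most $5$. So \eqref{progress} gives
\[
KZ\le\tfrac32\sum_{\text{crossings }L}\big(|\Xi(L)|+|\Xi(L^*)|\big)+5Z_{\rm bad}+Z_{\rm miss}.
\]
By the Cauchy--Schwarz inequality, \eqref{qv} and \eqref{errors},
\[
K\,\EE Z\le5\sqrt{\EE Z\,\EE T}+\frac{12}K\EE T\le\frac K2\EE Z+\frac{49}{2K}\EE T.
\]
Hence $\EE Z\le49K^{-2}\EE T$, and \eqref{tall} completes the proof.
\end{proof}

\section{Extraction of the Exponent}

The estimates so far concern the strands of $\omega$. The next lemma carries them over to the walk. Call a Borel set $\mathcal N$ of rays a \emph{tail set} if a ray belongs to $\mathcal N$ exactly when the ray with its first step deleted does.

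\begin{lemma}\label{transfer}
Let $\mathcal N$ be a tail set such that $\omega$ almost surely contains no ray from $\mathcal N$. Then the smart kinetic walk on $\Gamma$ satisfies $\PP(\gamma\in\mathcal N)=0$.
\end{lemma}

\begin{proof}
1. We first show that almost surely some ray avoids $\gamma$. Given its first step, $\gamma$ is the smart kinetic walk in the graph $G$ obtained by deleting the other edges at $o$. All but finitely many blocks lie in the component of $o$ in $G$. By (F2), applied far from $o$, there are probability measures $\mu$ with $\En_G(\mu)$ arbitrarily small. If no ray avoids $\gamma$ then $\mu(\widehat\gamma)=1$. By Corollary \ref{onesided} this has probability zero. Since $\Gamma$ is connected, there are almost surely a time $k$ and a ray from $\gamma_k$ which meets $\gamma$ only at $\gamma_k$.

2. Fix an extendable path $\eta=(\eta_0,\dots,\eta_k)$ from $o$ and an edge $f$ at $\eta_k$. Let $\mathcal B$ be the set of rays $\rho\in\mathcal N$ from $\eta_k$ for which some ray from $\eta_k$, beginning with $f$, meets $\rho$ only at $\eta_k$. We compare two measures on infinite walks from $\eta_k$. Let $\nu_1$ be the law of $(\gamma_k,\gamma_{k+1},\dots)$ on the event that $\gamma$ begins with $\eta$. Let $\nu_2$ be the law, on the event $f\in\omega$, of the walk which follows $\omega$ after arriving at $\eta_k$ by $f$. (A cycle is followed periodically.)

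Let $\rho\in\mathcal B$, $n\ge1$ and $\rho^n=(\rho_0,\dots,\rho_n)$. There is a bi--infinite path containing $f$ and $\rho$. So by \eqref{cyl} the cylinder of $\rho^n$ has $\nu_2$--measure $1/N(F(\rho^n))$. Its $\nu_1$--measure is at most $8/N(F(\rho^n))$, by Lemma \ref{law} and the monotonicity of $N$. A compact subset of $\mathcal B$ is the decreasing limit of the unions of the $n$--step cylinders which meet it. Thus $\nu_1\le8\nu_2$ on such subsets, and by regularity $\nu_1(\mathcal B)\le8\nu_2(\mathcal B)=0$. By part 1, summing over the countably many pairs $(\eta,f)$ proves the lemma.
\end{proof}

We can now assemble the result.

\begin{thm}\label{main}
Let $\gamma$ be the smart kinetic walk from any vertex $o$ of a trivalent lattice of dimension $d\ge3$. Put $R_n=\max_{k\le n}|\gamma_k-o|$ and $V_r=\#\{k:|\gamma_k-o|\le r\}$. Almost surely,
\[
V_r=O(r^2\log^2r)\qquad\text{and}\qquad R_n\le n^{1/2+o(1)},
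\]
where the implied constant is random. Consequently, almost surely,
\[
\lim_{n\to\infty}\frac{\log R_n}{\log n}=\frac12,\qquad\lim_{r\to\infty}\frac{\log V_r}{\log r}=2.
\]
The same holds for every ray contained in the uniform even subgraph $\omega$.
\end{thm}

\begin{proof}
The limits follow from the two bounds, since $V_{R_n}\ge n$. The rays which violate one of the bounds form a tail set. By Lemma \ref{transfer} it is enough to treat the rays in $\omega$. We may use the distance of \S4, since $|x-\ell y(x)|$ is bounded. By translation invariance we may also assume that the ray starts in $\beta$.

Let $L_x$ be the strand through $x$ if it is infinite, and the empty set otherwise. For $x\in\beta$, translation invariance, Proposition \ref{energy} and (F1) give
\[
(2r+1)^d\,\EE|L_x\cap\Lambda_r|\le\EE\sum_{\text{infinite }L}|L\cap\Lambda_{2r}|^2\le Cr^{d+2}.
\]
So $\EE|L_x\cap\Lambda_r|\le Cr^2$. Markov's inequality and the Borel--Cantelli lemma along $r=2^i$ give the first bound.

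For the second bound, fix $0<\e<1/2$. Choose $K$ so large that the factor $CK^{d-2}$ in Proposition \ref{renorm} is at most $(9K)^{d-2+\e}$. With $r_i=r_0(K)(9K)^i$, we get $M(r_i)=O(r_i^{d-2+\e})$.

Fix a directed edge starting in $\beta$. Let $\pi(n,r)$ be the probability that it is occupied and that the strand, followed from this edge, reaches distance $r$ within $n$ steps. The edge has $(2r+1)^d$ translates by $\ell\Z^d$ starting in $\Lambda_r$. Each translate for which the event occurs gives a path of length at most $n$, and such a path shares an edge with at most $Cn$ of the others. Selecting edge--disjoint paths greedily, we find
\[
(2r+1)^d\,\pi(n,r)\le CnM(r).
\]
For $n_i=\lfloor r_i^{2-2\e}\rfloor$ this gives $\pi(n_i,r_i)=O(r_i^{-\e})$, which is summable. So almost surely, for all large $i$, the first $n_i$ steps stay within distance $r_i$. The ratios $n_{i+1}/n_i$ are bounded, and hence $R_n=O(n^{1/(2-2\e)})$. Letting $\e\to0$ along a sequence completes the proof.
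\end{proof}

Finally, we record what this says about the end--to--end distance and about general domains.

\begin{cor}
Almost surely, $|\gamma_n-o|=n^{1/2+o(1)}$ along a set of times of density one. Moreover, almost surely, for every bounded open set $\mathcal D\subset\mathbb R^d$ containing the origin, the walk first leaves $\delta^{-1}\mathcal D$ after $\delta^{-2+o(1)}$ steps as $\delta\to0$.
\end{cor}

\begin{proof}
For each $0<\e<1/2$, the number of $n\le N$ with $|\gamma_n-o|\le N^{1/2-\e}$ is at most $V_{N^{1/2-\e}}=o(N)$. Together with the upper bound on $R_n$ and a diagonal argument, this gives the first claim. The second follows by placing $\mathcal D$ between two balls.
\end{proof}

\begin{remark}
The assumption $d\ge3$ enters through the flows \eqref{green} and through the third pairing in Definition \ref{switch}. On the hexagonal lattice neither is available, and the exponent is different. The loss $n^{o(1)}$ in Theorem \ref{main} comes from the constant in Proposition \ref{renorm}, which is paid once at each scale.
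\end{remark}

\end{document}
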